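# Stolz's conjecture on almost spin manifolds, and homotopy invariance of negative Yamabe invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Stolz's 1995 conjecture that a closed connected manifold of dimension at least five with spin universal cover admits positive scalar curvature if its fundamental class in twisted connective real K-homology vanishes. We then show that min(Y, 0), where Y is the Yamabe invariant, is a homotopy invariant of closed connected orientable manifolds of dimension at least five. Away from 2, the second proof extends the method of positive Baas–Sullivan singularities.

## 1. Introduction

We abbreviate "positive scalar curvature" to psc. Put K = K(ℤ/2,1) × K(ℤ/2,2) and w = (w₁,w₂): BO → K. For a CW complex X and a map ζ = (ζ₁,ζ₂): X → K, let B(ζ) be the homotopy pullback X ×_K BO. A *ζ-manifold* is a manifold with a lift of its stable normal bundle to B(ζ). The bordism groups of ζ-manifolds carry the twisted Atiyah–Bott–Shapiro orientation

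$$\alpha:\Omega_n(X;\zeta)\longrightarrow ko_n(X;\zeta).$$

Call a bordism class *positive* if it has a psc representative. The positive classes form a subgroup. Its image under α is denoted by $ko_n^+(X;\zeta)$.

A closed connected manifold M with fundamental group π is *almost spin* if its universal cover is spin. Its first two normal Stiefel–Whitney classes then come from a map u: Bπ → K, unique up to homotopy. We give M a u-structure over its classifying map c: M → Bπ. The map M → B(u) is 2-connected.

**Conjecture** (Stolz, 1995; see the introduction of [HJ]). If M is almost spin of dimension n ≥ 5 and α[M] = 0 in $ko_n(B\pi;u)$, then M admits a psc metric.

### Previous results

For spin manifolds the conjecture was proved by Stolz [S1, S2] at the prime 2, and by Jung (unpublished) and Führing [Fü] away from 2. Stolz's result applies directly when the twist comes from a vector bundle on Bπ, as for the pin manifolds of [BR2]. General twists are not of this form.

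Hebestreit and Joachim [HJ] attacked the general case. They proved a twisted Anderson–Brown–Peterson splitting, but found that several steps of Stolz's argument do not carry over, and left the conjecture open. I know of no later proof.

### New results

**Theorem A.** For all X, ζ and n, every element of the kernel of α: $\Omega_n(X;\zeta)\to ko_n(X;\zeta)$ is positive. After localization at 2, this kernel is the image of the transfer for ℍP²-bundles with structure group PSp(3).

**Corollary 1.** Stolz's conjecture is true. More precisely, an almost spin manifold M of dimension n ≥ 5 admits a psc metric if and only if $\alpha[M]\in ko_n^+(B\pi;u)$.

**Corollary 2.** Let M be as in Corollary 1, and suppose that Bπ has a model of dimension at most n+4. If the periodic class of M in $KO_n(B\pi;u)$ vanishes, then M admits a psc metric.

So the twisted Gromov–Lawson–Rosenberg conjecture (see [HJ, §2.3]) holds for such M whenever the twisted assembly map is injective. This extends [JS, Theorem 2.1] from spin to almost spin manifolds.

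Our second theorem concerns the Yamabe invariant Y(M). In dimensions n ≥ 5, Petean [Pe] proved Y(M) ≥ 0 for simply connected M. Botvinnik and Rosenberg [BR1, §2] showed that the condition Y(M) ≥ 0 depends only on the class of M in $ko_n(B\pi)$ if M is spin. If M is orientable with non-spin universal cover, they showed that it depends only on the class in $H_n(B\pi)$. The ko-class is not a homotopy invariant. We replace it by the homology class, for all twists.

**Theorem B.** Let M be a closed connected manifold of dimension n ≥ 5 that is orientable or almost spin.

1. If a closed manifold M′ is homotopy equivalent to M, then min(Y(M′),0) = min(Y(M),0).
2. If $c_*[M]=0$ in $H_n(B\pi;\mathbb Z^{w_1})$, then Y(M) ≥ 0.

The spin and almost spin cases are the new ones. Part 1 fails in dimension four, even for homeomorphic manifolds [Le]. It also fails for Y itself, because some exotic spheres admit no psc metric. According to the recent preprint [O], which we do not use, Y is negative for manifolds with nonzero simplicial volume.

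### The method

Hanke [Ha] proves a homology invariance principle for psc as follows. One obtains a small homology theory from bordism by killing *singularity types* that carry psc metrics. A class in the kernel is then assembled from products of singularity types with arbitrary pieces, and shrinking the singularity types makes it positive. The idea has antecedents in [RS, Fü].

For Theorem A at the prime 2 we use *finite spectra* mapping to MSpin, which we call singularity types by analogy. We show that the twisted kernel is generated by products of untwisted singularity types with arbitrary twisted cycles. Positivity is therefore needed only for the untwisted factor, where it is known.

For Theorem B we also allow singularity types that are merely scalar-flat or collapsible. These suffice to pass from ko to ordinary homology.

## 2. Twisted theories as modules

We work in the ∞-category of spectra, with sphere spectrum 𝕊. Write R = MSpin. The orientation α: R → ko is an E∞ ring map [Jo].

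Identify K with BO/BSpin, and let γ be the universal stable bundle of rank zero on BO. The Thom spectra of the fibres of w form a local system $L=w_!\mathbb S^\gamma$ of R-modules on K. Its fibre at the base point is R, and $w^*L\simeq R\wedge\mathbb S^\gamma$. The module structure is induced by Whitney sum. Put

$$L'=ko\otimes_R L,\qquad R_\zeta=\operatorname{colim}_X\zeta^*L,\qquad ko_\zeta=\operatorname{colim}_X\zeta^*L'=ko\otimes_R R_\zeta .$$

Then $R_\zeta$ is the Thom spectrum of B(ζ), so $\Omega_n(X;\zeta)=\pi_nR_\zeta$. Also $ko_n(X;\zeta)=\pi_nko_\zeta$, and the twisted orientation is induced by $\alpha_L=\alpha\otimes 1:L\to L'$. See [ABG] for this formalism, and the last appendix of [HJ] together with [HS] for the comparison with the operator-theoretic definitions.

Similarly, R → Hℤ induces

$$h:\Omega_n(X;\zeta)\to\pi_n(H\mathbb Z\otimes_RR_\zeta)=H_n(X;\mathbb Z^{\zeta_1}),$$

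which sends a manifold to the image of its fundamental class.

Away from 2 the twist can be removed. Let $q:\widehat X\to X$ be the homotopy fibre of ζ. Since ζq is trivialized, q induces an R-module map $q_*:R\wedge\widehat X_+\to R_\zeta$. On bordism classes it leaves the underlying manifold unchanged.

**Lemma 2.1.** After inverting 2, $q_*$ has an R-linear section. In particular, after inverting 2, it maps the kernels of α and h on $\Omega_n^{\rm Spin}(\widehat X)$ onto the respective kernels on $\Omega_n(X;\zeta)$.

*Proof.* The homotopy fibres of q are equivalent to ΩK ≃ ℝP^∞ ⊔ ℝP^∞. Let $\mathcal F$ be the local system $x\mapsto\Sigma^\infty_+q^{-1}(x)[1/2]$ on X. Since ℝP^∞ is ℤ[1/2]-acyclic, $\mathcal F$ agrees with the corresponding local system for the double cover of X formed by the components of the fibres.

The transfer of this double cover, followed by the augmentation $\mathcal F\to\mathbb S[1/2]$, has degree 2 on each fibre. It is therefore an equivalence, so the augmentation has a section.

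Smashing the augmentation with $\zeta^*L$ and taking the colimit over X gives $q_*[1/2]$. Hence $q_*[1/2]$ has an R-linear section. By R-linearity, the section commutes with base change to ko and to Hℤ, so it preserves both kernels. ∎

## 3. Finite spectra as singularity types

In this section all spectra are localized at 2, and cohomology has 𝔽₂ coefficients. Let 𝒜 be the Steenrod algebra and 𝒜(1) the subalgebra generated by Sq¹ and Sq².

### Three known results

**(I) The Anderson–Brown–Peterson splitting [ABP].** There is an equivalence

$$\theta=(\theta_j):R\xrightarrow{\ \simeq\ }\prod_{j\ge0}E_j\simeq\bigvee_{j\geq 0} E_j$$

with E₀ = ko and θ₀ = α. Every other $E_j$ is a suspension of ko, of $ko\langle2\rangle=\tau_{\ge2}ko$, or of H𝔽₂. The bottom degrees $d_j$ of the $E_j$ are positive for j > 0 and tend to infinity. Each $H^*E_j$ is a cyclic 𝒜-module, because

$$H^*ko=\mathcal A\otimes_{\mathcal A(1)}\mathbb F_2,\qquad H^*ko\langle2\rangle=\Sigma^2\mathcal A/\mathcal A\,Sq^3,\qquad H^*H\mathbb F_2=\mathcal A .$$

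**(II) The twisted splitting [HJ].** The map $\alpha_L:L\to L'$ has a section σ as a map of local systems of spectra on K.

We recall the reason in our notation. Each $E_j$ is a ko-module. Under the Thom isomorphism, $\theta_j$ corresponds to a class in $E_j^0(B\mathrm{Spin})$. This class is a lift of a KO-Pontryagin class or a polynomial in Stiefel–Whitney classes, and it comes from BSO. Since BSO is a retract of BO, it extends to BO. For j = 0 we take the extension 1.

By adjunction and the equivalence $w^*L\simeq R\wedge\mathbb S^\gamma$, classes in $E_j^0(BO)$ are the same as maps $L\to E_j\otimes_RL$ of local systems of spectra. So θ extends to an equivalence $L\to\prod_jE_j\otimes_RL$ with zeroth component $\alpha_L$. This gives σ. We will not need σ to have any linearity or multiplicativity.

**(III) Stolz's transfer theorem [S1, S2].** Let G = PSp(3). The universal ℍP²-bundle over BG has spin vertical tangent bundle. Its Pontryagin–Thom map $t:\Sigma^8BG_+\to R$ satisfies αt ≃ 0. The R-linear extension

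$$T:\Sigma^8BG_+\wedge R\to R$$

lifts to a split surjection of spectra onto the fibre of α. In particular, every map of spectra z: Z → R with αz ≃ 0 factors through T.

### The singularity types

**Lemma 3.1.** For each j there are a finite spectrum $Z_j$, with a single bottom cell $b_j:S^{d_j}\to Z_j$, and a map $e_j:Z_j\to E_j$, such that

- $e_jb_j$ is nonzero in cohomology, and
- $H^*(Z_j\wedge ko)\cong H^*E_j$ as 𝒜-modules.

*Proof.* For finite Z we have $H^*(Z\wedge ko)\cong\mathcal A\otimes_{\mathcal A(1)}H^*Z$. Up to suspension there are three cases.

For ko, take the unit 𝕊 → ko.

For H𝔽₂, take a finite spectrum whose cohomology is free of rank one over 𝒜(1). Such spectra exist by [DM]. Map it to H𝔽₂ by its bottom cohomology class.

For $\Sigma^{-2}ko\langle2\rangle$, choose a minimal 2-local cell structure, so that the cellular differentials vanish mod 2. In degrees at most 4 the cohomology has basis

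$$\iota,\quad Sq^1\iota,\quad Sq^2\iota,\quad Sq^2Sq^1\iota,\quad Sq^2Sq^2\iota,\quad Sq^4\iota .$$

Let Z be the 3-skeleton together with one 4-cell on which Sq²Sq²ι is nonzero. Then $H^*Z$ is a five-dimensional cyclic 𝒜(1)-module whose generator is killed by Sq³. Since 𝒜(1)/𝒜(1)Sq³ has dimension five, $H^*Z\cong\mathcal A(1)/\mathcal A(1)Sq^3$. The inclusion of Z is the required map. ∎

For j > 0, let $z_j:Z_j\to R$ be $e_j$ followed by the inclusion of the summand $E_j$. Then $\alpha z_j\simeq0$. These maps are our singularity types. Put Z₀ = 𝕊 and let z₀ be the unit of R.

Regard the $Z_j$ and R as constant local systems on K. Define maps of local systems

$$\Phi_j:\ Z_j\wedge L'\xrightarrow{\ z_j\wedge\sigma\ }R\wedge L\longrightarrow L,$$

where the second arrow is the module action. Thus Φ₀ = σ.

**Proposition 3.2.** The map $\Phi=(\Phi_j):\bigvee_{j\ge0}Z_j\wedge L'\to L$ is an equivalence. Moreover, $\alpha_L\Phi_0\simeq\mathrm{id}$, and $\alpha_L\Phi_j\simeq0$ for j > 0.

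*Proof.* The map $\alpha_L$ is R-linear, and R acts on L′ through α. Hence $\alpha_L\Phi_j$ is the composite

$$Z_j\wedge L'\xrightarrow{\ \alpha z_j\wedge\mathrm{id}\ }ko\wedge L'\longrightarrow L'.$$

This proves the second assertion.

Since K is connected, it suffices to prove the first assertion on the fibre over the base point. There Φ is a map

$$\Phi:D=\bigvee_j Z_j\wedge ko\longrightarrow R .$$

Let $\beta_j:S^{d_j}\to Z_j\wedge ko$ be the smash product of $b_j$ with the unit. By Lemma 3.1, $H^*(Z_j\wedge ko)$ is cyclic on its bottom class. So restriction along the $\beta_j$ gives an isomorphism

$$\mathbb F_2\otimes_{\mathcal A}H^*D\xrightarrow{\ \cong\ }\bigoplus_jH^*(S^{d_j}). \tag{1}$$

The section σ preserves the unit, because ασ ≃ id and α is an isomorphism on π₀. Therefore $\Phi\beta_j\simeq z_jb_j$.

Let $g_i\in H^{d_i}R$ be the pullback under $\theta_i$ of the generator of $H^*E_i$. By construction, $(z_jb_j)^*g_i$ is nonzero for i = j and zero otherwise. By (1), the classes $\Phi^*g_i$ span the 𝒜-indecomposables of $H^*D$. As $H^*D$ is bounded below, $\Phi^*$ is surjective.

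By (I) and Lemma 3.1, $H^*R$ and $H^*D$ have the same finite dimension in each degree. So $\Phi^*$ is an isomorphism. Both spectra are connective and of finite type over $\mathbb Z_{(2)}$, so Φ is an equivalence. ∎

Define the twisted transfer by

$$T_\zeta:\ \Sigma^8BG_+\wedge R_\zeta\xrightarrow{\ t\wedge1\ }R\wedge R_\zeta\longrightarrow R_\zeta .$$

**Proposition 3.3.** On 2-local homotopy groups, $\ker\alpha=\operatorname{im}T_\zeta$.

*Proof.* Since αt ≃ 0, the image lies in the kernel.

For the converse, pull Proposition 3.2 back to X and take colimits. This gives

$$\pi_nR_\zeta\cong\pi_nko_\zeta\oplus\bigoplus_{j>0}\pi_n(Z_j\wedge ko_\zeta),$$

and α is the projection to the first summand. The j-th summand maps to $\pi_nR_\zeta$ through the product

$$m_j:\ Z_j\wedge R_\zeta\xrightarrow{\ z_j\wedge1\ }R\wedge R_\zeta\longrightarrow R_\zeta .$$

So ker α lies in the sum of the images of the $m_j$ with j > 0.

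For j > 0, (III) gives a map $y_j:Z_j\to\Sigma^8BG_+\wedge R$ with $z_j\simeq Ty_j$. By associativity of the R-action, $m_j$ is the composite

$$Z_j\wedge R_\zeta\xrightarrow{\ y_j\wedge1\ }\Sigma^8BG_+\wedge R\wedge R_\zeta\longrightarrow\Sigma^8BG_+\wedge R_\zeta\xrightarrow{\ T_\zeta\ }R_\zeta .$$

Hence its image lies in that of $T_\zeta$. ∎

## 4. Proof of Theorem A and its corollaries

*Proof of Theorem A.* The group $\pi_n(\Sigma^8BG_+\wedge R_\zeta)$ is the bordism group of closed ζ-manifolds of dimension n−8 with a principal G-bundle. By the Pontryagin–Thom construction, $T_\zeta$ sends such a manifold to the total space of the associated ℍP²-bundle. The ζ-structure on the total space is the sum of the structure on the base and the vertical spin structure. Proposition 3.3 is thus the second assertion of the theorem.

The group G acts isometrically on ℍP². By O'Neill's formula, a connection metric with sufficiently small fibres has positive scalar curvature. So the image of $T_\zeta$ consists of positive classes.

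Let $x\in\Omega_n(X;\zeta)$ satisfy α(x) = 0. By Proposition 3.3, an odd multiple of x is positive.

The theorem of Jung and Führing [Fü] (see also [S3, §3.5]) says that, for any space X′, the kernel of $\Omega_n^{\rm Spin}(X')\to ko_n(X')$ consists of positive classes after inverting 2. Apply it to $\widehat X$. By Lemma 2.1, $2^ax$ is positive for some a.

Two coprime multiples of x are positive, so x is positive. ∎

We use the following standard fact; see [RS] and the second appendix of [HJ].

**Bordism principle.** Let M be a closed connected B-manifold of dimension at least five, with M → B 2-connected. Then M is obtained from any nonempty B-bordant manifold by surgeries of codimension at least three.

Such surgeries preserve psc, by the theorem of Gromov–Lawson and Schoen–Yau.

*Proof of Corollary 1.* Suppose α[M] = α[N] with N psc. By Theorem A, [M] − [N] is positive. So [M] is positive, and M admits a psc metric by the bordism principle. The converse holds by definition. ∎

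*Proof of Corollary 2.* The fibre of ko → KO has homotopy only in degrees at most −5. By the twisted Atiyah–Hirzebruch spectral sequence, its twisted homology in degree n vanishes on a complex of dimension at most n+4. So $ko_n(B\pi;u)\to KO_n(B\pi;u)$ is injective, and Corollary 1 applies. ∎

## 5. The Yamabe invariant

In this section n ≥ 5. For a closed n-manifold N put

$$I(N)=\inf_g\int_N\max(-\mathrm{scal}_g,0)^{n/2}\,d\mathrm{vol}_g .$$

This is additive under disjoint unions. Hölder's inequality gives $Y(N)\ge-I(N)^{2/n}$. If N is connected, evaluating the integral on Yamabe metrics shows that

$$\min(Y(N),0)=-I(N)^{2/n}. \tag{2}$$

Call N *negligible* if I(N) = 0, and call a bordism class negligible if it has a negligible representative. These classes form a subgroup containing the positive classes.

**Proposition 5.1.** Every element of the kernel of $h:\Omega_n(X;\zeta)\to H_n(X;\mathbb Z^{\zeta_1})$ is negligible.

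For x ∈ ker h, we show in §5.1 that some $2^ax$ is negligible, and in §5.2 that an odd multiple of x is negligible. Together these prove the proposition.

### 5.1. Away from 2: scalar-flat singularities

We use manifolds with Baas–Sullivan singularities of types $P_i$ as in [Ha, §§2–3]. Such a manifold V has corners and collared faces $\partial_0V,\partial_1V,\dots,\partial_kV$. For ω ⊂ {1,…,k} there are compatible identifications

$$\bigcap_{i\in\omega}\partial_iV=V(\omega)\times\prod_{i\in\omega}P_i .$$

The face $\partial_0V$ is its boundary.

The next lemma is an analogue of the construction in [Ha, §3]. The logarithmic cutoff in its proof is borrowed from Cheeger and Gromov [CG].

**Lemma 5.2.** Suppose that each $P_i$ is closed, has dimension $p_i>0$, and carries a metric $h_i$ with $\mathrm{scal}\ge0$. Let V be compact of dimension n+1, with $\partial_0V$ disjoint from the other faces. Then V contains a smooth codimension-zero bordism from $\partial_0V$ to a negligible manifold.

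*Proof.* Let $t_i\in[0,1)$ be the collar coordinate of $\partial_iV$ for i ≥ 1, and set $t_i=1$ outside that collar. Choose a compatible metric g on V [Ha, Lemma 3.4]. On the intersection of the collars indexed by ω it has the form

$$g(\omega)\oplus\bigoplus_{i\in\omega}(dt_i^2\oplus h_i).$$

Choose a smooth function ψ on [0,1] with ψ(0) = 2, with ψ′ < 0 on [0,½), and with ψ = 0 on [½,1]. Then 1 is a regular value of $\Psi=\sum_i\psi(t_i)$. The set {Ψ ≤ 1} is a smooth bordism from $\partial_0V$ to the closed manifold $N=\Psi^{-1}(1)$.

Choose a smooth φ: [0,1] → [0,1] equal to 1 on [0,½] and to 0 on [¾,1]. For 0 < ε < 1 put $f_i=\varphi(t_i)\log\varepsilon$. Define $g_\varepsilon$ by replacing $h_i$ with $e^{2f_i}h_i$ in the i-th collar. This is well defined because the product structures are compatible.

The manifold N is covered by finitely many patches $U\times\prod_{i\in\omega}P_i$ on which the induced metric is $g_U\oplus\bigoplus e^{2f_i}h_i$. Here $g_U$ is independent of ε and the $f_i$ are functions on U. The scalar curvature of this warped product is

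$$\mathrm{scal}_{g_U}+\sum_i\Big(e^{-2f_i}\mathrm{scal}_{h_i}-2p_i\Delta f_i-p_i|\nabla f_i|^2\Big)-\Big|\sum_ip_i\nabla f_i\Big|^2 .$$

Since $\mathrm{scal}_{h_i}\ge0$, it is at least $-C(1+|\log\varepsilon|)^2$, with C independent of ε.

At every point of N some $t_i$ is less than ½, so at least one factor is scaled by ε. No factor is enlarged. Hence $\mathrm{vol}(N,g_\varepsilon)\le\varepsilon\,\mathrm{vol}(N,g)$, and

$$I(N)\le C'\varepsilon(1+|\log\varepsilon|)^n\longrightarrow0\qquad(\varepsilon\to0).\qquad∎$$

The ring $\Omega_*^{\rm Spin}[1/2]$ is polynomial on generators $P_i$ of dimension 4i, i ≥ 1. We take P₁ to be a K3 surface, which has a Ricci-flat metric by Yau's theorem. The ring $ko_*[1/2]$ is polynomial on α(P₁). For i ≥ 2 we subtract a multiple of $P_1^i$ from $P_i$ and multiply by a power of 2, to arrange that $P_i$ is an integral class with $\alpha(P_i)=0$. By [S1] we may then choose $P_i$ to be psc.

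The $P_i$ form a regular sequence with quotient ℤ[1/2]. By Baas's exact sequences [Ba], spin bordism with these singularities becomes ordinary homology after inverting 2; compare [Ha, §2].

So for every class in the kernel of $\Omega_n^{\rm Spin}(\widehat X)\to H_n(\widehat X)$, a 2-power multiple bounds a compact spin manifold with these singularities over $\widehat X$. That multiple is negligible by Lemma 5.2. Lemma 2.1 now shows that $2^ax$ is negligible for some a.

### 5.2. At 2: circles and a quarter of a K3 surface

Let ℓ be the Möbius line bundle over S¹. Its Thom space is ℝP². The vertical tangent bundle of the circle bundle S(ℝ⊕ℓ) → S¹ is identified with the pullback of ℓ by the rotation field. Its transfer is therefore a map

$$\lambda:\Sigma^\infty\mathbb{RP}^2\to\mathbb S .$$

On the bottom cell λ is the circle with its invariant framing, which is the Hopf element η. This is the beginning of the Kahn–Priddy map. Let $C_\lambda$ be its cofibre.

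We need the geometric meaning of these spectra. A class in $\pi_m(\mathbb{RP}^2\wedge R_\zeta)$ is represented by a closed (m−1)-manifold S with a map to S¹ and a ζ-structure on the stable inverse of TS⊕ℓ. The map λ sends it to the pulled-back circle bundle $\widehat S$.

By the Pontryagin–Thom construction and the five lemma, $\pi_m(C_\lambda\wedge R_\zeta)$ is the bordism group of pairs (W,S), where W is a compact m-dimensional ζ-manifold with $\partial W=\widehat S$. Such a pair is null-bordant when S = ∂S′ for some S′ such that the closed manifold $W\cup-\widehat{S'}$ bounds. This is bordism with a fibred circle singularity.

Let W₀ be the minimal resolution of (T² × D²)/±1, where T² = ℂ/ℤ[i]. It is a neighbourhood of one of the four singular fibres of an elliptic Kummer surface, from which it inherits a spin structure. Its intersection form is the negative semidefinite affine D₄ form, so its signature is −4.

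Forgetting the first circle of T² exhibits ∂W₀ = (T² × S¹)/±1 as $\widehat S_0$, where S₀ is a Klein bottle mapping to S¹/±1.

We check that the spin structure descends. The bundle TS₀⊕ℓ is spin. On the flat part of the Kummer surface, the spin structure comes from the translation-invariant holomorphic 2-form. Along a circle fibre it is therefore given by the invariant framing, as is any spin structure pulled back from TS₀⊕ℓ. The difference of the two is a class in H¹(∂W₀;ℤ/2) that vanishes on the fibre, so it comes from S₀. We may thus choose the structure on TS₀⊕ℓ so that they agree. We obtain a class

$$v=[W_0,S_0]\in\pi_4(C_\lambda\wedge R).$$

**Lemma 5.3.** We have $\pi_1(C_\lambda\wedge R)=\pi_2(C_\lambda\wedge R)=0$, and v generates $\pi_4(C_\lambda\wedge R)$.

*Proof.* In degrees 0 to 4 the groups $\pi_*R$ are ℤ, ℤ/2·η, ℤ/2·η², 0 and ℤ·[K3]. Write ℝP² = S¹ ∪₂ e². Then π₁ and π₂ of ℝP² ∧ R have order two and come from the bottom cell, and π₃ has order four. So λ ∧ R is an isomorphism on π₁ and π₂, which gives the first claim. It also follows that [K3] generates a subgroup of index at most four in $\pi_4(C_\lambda\wedge R)$.

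The assignment (W,S) ↦ sign(W) is a homomorphism on this group. Indeed, every four-dimensional circle bundle $\widehat{S'}$ has an orientation-reversing fibrewise reflection. So it has signature zero, and Novikov additivity applies.

This homomorphism takes the values −16 on [K3] and −4 on v. By the bound on the index, it is an isomorphism onto 4ℤ. Hence v is a generator. ∎

Let Q be the cofibre of the R-module map $v:\Sigma^4R\to C_\lambda\wedge R$, and let F be the fibre of the natural map R → Q.

**Lemma 5.4.**

1. The ko-module map $ko\to ko\otimes_RQ$ factors through ko → Hℤ.
2. There is a finite spectrum Z with F ≃ Z ∧ R as R-modules.

*Proof.* (1) The map α is an isomorphism on homotopy groups in degrees at most 7. By Lemma 5.3, the groups π₁, π₂ and π₄ of $ko\otimes_RQ$ vanish.

Wood's theorem gives ku ≃ ko ∧ Cη, and Hℤ is the cofibre of the Bott map Σ²ku → ku. So Hℤ is obtained from ko by attaching ko-module cells of dimensions 2, 3 and 5. The obstructions to extending over these cells lie in the three vanishing groups.

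(2) The module F is the cofibre of the map Σ³R → ℝP² ∧ R given by the boundary of v. The unit 𝕊 → R is 3-connected, so this boundary comes from a stable map S³ → ℝP². Let Z be the cofibre of that map. ∎

Now let x ∈ ker h, and localize at 2. By Lemma 5.4(1), α(x) maps to zero in $\pi_n(Q\otimes_Rko_\zeta)$. It therefore lifts to

$$\pi_n(F\otimes_Rko_\zeta)=\pi_n(Z\wedge ko_\zeta).$$

The section σ of (II) lifts it further to $\pi_n(Z\wedge R_\zeta)=\pi_n(F\otimes_RR_\zeta)$. Let $x'\in\pi_nR_\zeta$ be the image of this lift. Then α(x′) = α(x), and x′ maps to zero in $\pi_n(Q\otimes_RR_\zeta)$.

After replacing x by an odd multiple, we may assume that x′ is integral and that these two statements hold integrally. By Theorem A, x − x′ is positive. It remains to show that x′ is negligible.

By the definition of Q, the image of x′ in $\pi_n(C_\lambda\wedge R_\zeta)$ is v·[P] for a closed ζ-manifold P of dimension n−4. By the geometric description above, x′ is represented by

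$$N=(W_0\times P)\cup\widehat S,\qquad\text{where }\partial S=S_0\times P .$$

This manifold has an F-structure, with fixed points allowed, given by two charts.

- The first chart is int(W₀) × P. Rotation of D² is holomorphic and commutes with −1, so it induces a nontrivial circle action on this chart.
- The second chart is $\widehat S$ together with a collar of ∂W₀ × P in W₀ × P. On the double cover that trivializes ℓ, the circle acts by rotating the fibres. The deck transformation inverts this action.

The double cover of the overlap is T² × S¹ × (interval) × P. There the two actions rotate different circle factors, so they commute.

Paternain and Petean [PP] proved that a closed manifold of dimension at least three with an F-structure, possibly of rank zero, has nonnegative Yamabe invariant. Applying this and (2) to each component gives I(N) = 0. This completes the proof of Proposition 5.1. ∎

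### 5.3. Proof of Theorem B

Suppose first that M is almost spin. Let M′ be a closed connected u-manifold with h[M′] = h[M]. By Proposition 5.1, M is u-bordant to M′ ⊔ N for some negligible N. By the bordism principle, M is obtained from M′ ⊔ N by surgeries of codimension at least three.

Such surgeries do not decrease min(Y,0), by [PY]; see also [ADH, Corollary 1.4]. Hence

$$\min(Y(M),0)\ \ge\ -I(M'\sqcup N)^{2/n}\ =\ \min(Y(M'),0). \tag{3}$$

Taking M′ = Sⁿ with a bounding structure proves part 2.

For part 1, let f: M′ → M be a homotopy equivalence. Stiefel–Whitney classes are homotopy invariant, so M′ has a u-structure over cf. After reversing this structure if necessary, h[M′] = h[M], and (3) applies. Exchanging M and M′ gives equality.

Finally, suppose that M is orientable with non-spin universal cover. The same argument applies with B = Bπ × BSO. In place of Proposition 5.1 we use the theorem of Stolz, Jung and Führing that the kernel of $\Omega_n^{SO}(B\pi)\to H_n(B\pi;\mathbb Z)$ consists of positive classes [RS, Fü], [S3, §3.5]. ∎
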